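\documentclass{amsart}
\usepackage{a4,amssymb,amsmath}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\s}{\sigma}

\begin{document}

\title[Monge's problem in analytic sub-Riemannian manifolds]{Monge's transport problem in Carnot groups and analytic sub-Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Monge transport problem, Transport rays, Carnot group, Sub-Riemannian distance, Abnormal minimizers}
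\subjclass[2020]{49Q22 (53C17, 35H20)}

\begin{abstract}
Monge's transport problem, with the Carnot--Carath\'eodory distance as cost and an absolutely continuous initial measure, has a solution on every complete real-analytic sub-Riemannian manifold, and in particular on every Carnot group. Nothing is assumed about abnormal minimizers, branching or measure contraction. We also show that, up to a null set, the transport rays of any 1-Lipschitz function decompose its transport set into normal geodesics in an absolutely continuous way.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Monge asked in 1781 for the cheapest way to rearrange one mass distribution into another, the price being the total distance travelled. For Borel probability measures $\mu$, $\nu$ on a metric space $(M,d)$, the question is whether
\begin{equation*}
\mathsf T\mapsto \int_M d(x,\mathsf T(x))\,d\mu(x)
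\end{equation*}
attains its infimum among the Borel maps with $\mathsf T_\sharp\mu=\nu$.

De Pascale and Rigot \cite{dpr} answered it positively in the Heisenberg group and suggested that other geodesic spaces should follow. We treat all analytic sub-Riemannian structures. Throughout, $M$ is a connected real-analytic manifold of dimension $n$ with a smooth positive measure $\vol$, and $X=(X_1,\dots,X_m)$ is a bracket generating family of analytic vector fields. The distance $d(x,y)$ is the infimum of $\int|v|$ over the curves $\dot\g=\sum v_iX_i(\g)$ from $x$ to $y$, and we assume that it is complete. This covers Carnot groups of every rank and step. It also allows the rank and the growth vector to vary.

\begin{thm}\label{mainthm}
Let $\mu$, $\nu$ be Borel probability measures on $M$ with finite first moments, and let $\mu\ll\vol$. Then Monge's problem has a solution. More precisely, among the optimal plans for the cost $d$ exactly one minimizes $\int\sqrt{1+d^2}$, and this plan is induced by a map.
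\end{thm}

The theorem rests on a description of transport rays. Given a 1-Lipschitz function $u$, write $x\succeq y$ if $u(x)-u(y)=d(x,y)$, and set
\begin{equation*}
R(x):=\{y;\ x\succeq y\text{ or }y\succeq x\},\qquad \cT:=\{x;\ R(x)\neq\{x\}\}.
\end{equation*}

\begin{thm}\label{raythm}
There is a Borel set $\cT_0\subset\cT$ with $\vol(\cT\setminus\cT_0)=0$ such that:

(i) for $x\in\cT_0$, the set $R(x)$ is a normal minimizing geodesic containing $x$ in its interior, $u$ decreases along it at unit rate, and $R(x')=R(x)$ for all $x'\in R(x)\cap\cT_0$;

(ii) every Borel subset of $\cT_0$ with positive volume meets one of these geodesics in a set of positive length.
\end{thm}

Property (ii) is the classical difficulty of the subject. It was the gap in Sudakov's argument \cite{sudakov}, and it fails for some families of disjoint segments in $\R^3$ \cite{akp}. Monge's problem was solved in Euclidean space in \cite{eg,cfm,tw,ap}, on Riemannian manifolds in \cite{fm}, and for arbitrary norms in \cite{cdp}. The proof in \cite{dpr} uses two properties of the Heisenberg group: geodesics do not branch, and the Measure Contraction Property holds. Bianchini and Cavalletti \cite{bc} showed that these two properties suffice in general, and Cavalletti \cite{cav,cav2} weakened the first one to essential non-branching. In this way one reaches, for instance, the Carnot groups of step two \cite{br,milman}.

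In higher step both properties are lost. Borza and Rizzi \cite{borza} proved that measure contraction fails in the Engel group and in the Martinet structure. Rossi, Schiavoni Piazza and Socionovo \cite{rss} found minimizing geodesics in Carnot groups which branch and are not smooth. The methods of \cite{al,fr} for the cost $d^2$ need a regularity of the distance in charts which abnormal minimizers can destroy. To our knowledge, Theorems~\ref{mainthm} and~\ref{raythm} were open for general Carnot groups.

We argue by contradiction, starting from a set $E$ of positive volume on which the flow along the rays degenerates. We blow up around short normal geodesics, keeping the time interval fixed and shrinking the perturbations of the control. Analyticity makes these blow-ups compact (Lemma~\ref{tame}). Among those in which $E$ has full density we make two successive selections. The first minimizes the homogeneous dimension, and the second maximizes a function of a second order Taylor polynomial. Together they force all the later blow-ups that we meet to live on one Carnot group, and the potential to be asymptotically superharmonic there (Lemma~\ref{chains}). This group is in general not a tangent cone of $M$. A Calder\'on--Zygmund estimate, in the rough geometry determined by the potential itself, turns this one-sided information into a control at all scales around most points (Propositions~\ref{cz} and~\ref{large}). The rays from these points are normal and do not collapse volume, which contradicts the choice of $E$.

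Several ingredients come from elsewhere. Touching from below to obtain normal minimizers is used in \cite{rt,agr}. The choice of an extremal jet is modelled on Preiss' use of almost maximal derivatives \cite{preiss}. The stopping time is in the spirit of \cite{caf,ds}, and the square function is Dorronsoro's \cite{dor}. The idea of deducing (ii) from the evolution of sets along rays is from \cite{bc}. The secondary variational problem is used as in \cite{akp,cdp,dpr}.

Sections~\ref{opttrans} and~\ref{prelim} contain preliminaries. Section~\ref{potentials} introduces regular sets and states the key result, Theorem~\ref{key}. Its proof occupies four sections: the selection of the blow-up (Section~\ref{selection}), the stopping time (Section~\ref{stopping}), the Calder\'on--Zygmund estimate (Section~\ref{czsection}) and the conclusion (Section~\ref{density}). Theorems~\ref{mainthm} and~\ref{raythm} are proved in Section~\ref{conclusion}. Section~\ref{extensions} comments on the scope of the method.

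%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries on optimal transportation}\label{opttrans}

Let $\mu$, $\nu$ have finite first moments. Let $\Pi(\mu,\nu)$ be the set of probability measures on $M\times M$ with marginals $\mu$ and $\nu$, and $\Pi_1(\mu,\nu)$ the set of those which minimize $\int d$. For the following facts see \cite{ap,villani}.

\begin{thm}\label{otfacts}
(i) There is a 1-Lipschitz function $u$ such that a plan belongs to $\Pi_1(\mu,\nu)$ if and only if it is concentrated on $\{(x,y);\ x\succeq y\}$.

(ii) For a lower semicontinuous $c:M\times M\to[0,+\infty]$, the integral of $c$ has a minimizer in $\Pi(\mu,\nu)$. If the minimum is finite, every minimizer is concentrated on a $\s$-compact set $\Gamma$ such that $c(x,y)+c(x',y')\le c(x,y')+c(x',y)$ for all $(x,y)$, $(x',y')\in\Gamma$.

(iii) A plan concentrated on a $\s$-compact graph is induced by a Borel map.
\end{thm}

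Let $\Pi_2(\mu,\nu)$ be the set of minimizers of $\int\sqrt{1+d^2}$ in $\Pi_1(\mu,\nu)$.

\begin{lem}\label{monotone}
The set $\Pi_2(\mu,\nu)$ is nonempty and convex. Each of its elements is concentrated on a $\s$-compact set $\Gamma\subset\{x\succeq y\}$ with the following property: if $(x,y)$, $(x',y')\in\Gamma$, $x\succeq x'\succeq y$ and $x\neq x'$, then $u(y)\ge u(y')$.
\end{lem}

\begin{proof}
Apply Theorem~\ref{otfacts}(ii) to the cost equal to $\sqrt{1+(u(x)-u(y))^2}$ if $x\succeq y$ and to $+\infty$ otherwise. The relation $\succeq$ is transitive, so the four costs involved are finite. Since $u(x)>u(x')$, strict convexity excludes $u(y)<u(y')$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries on control systems and Carnot groups}\label{prelim}

\subsection{Limits}
Most objects below depend on an index $j$, often omitted. To avoid subsequences we fix a free ultrafilter on the integers. Limits in $j$ and the symbols $o$, $O$ refer to it, and statements are meant for a set of indices belonging to it. Constants never depend on $j$.

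We use two principles without further comment. If a quantity defined on sets $\mathcal S_j$ is bounded, or tends to $0$, along every sequence $s_j\in\mathcal S_j$, then it does so uniformly. If countably many statements hold for each fixed small value of a parameter, then they hold when the parameter tends to $0$ slowly enough.

The \emph{lower limit}, or $\Gamma$-limit, of functions $f_j$ is
\begin{equation*}
\psi(q):=\sup_{\rho>0}\ \lim_j\ \inf_{|q'-q|<\rho}f_j(q').
\end{equation*}
It is lower semicontinuous, and $\lim f_j(q_j)\ge\psi(q)$ whenever $q_j\to q$, with equality for some such sequence. On lower semicontinuous functions $\R^n\to[-\infty,+\infty]$ this convergence is that of the epigraphs, and it is metrizable. We write $|A|$ for the Lebesgue measure of $A\subset\R^n$.

\subsection{Systems and frames}
A \emph{system} on an open set $U$ is a family $Y=(Y_1,\dots,Y_m)$ of vector fields depending analytically on $(t,q)\in[0,\tau]\times U$. A \emph{trajectory} is a solution of $\dot\g=\sum v_iY_i(t,\g)$, together with its control $v\in L^2$. Its action is $\cA(\g):=\frac12\int|v|^2$.

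A \emph{frame} at $x$ consists of $n$ iterated brackets $V_1,\dots,V_n$ of the fields $Y_i(t)$, each entry having its own time, which are independent at $x$. If there is one, $Y$ is \emph{generating} at $x$. The least total length of a frame is the \emph{homogeneous dimension} at $x$, and the frames which realize it are \emph{adapted}. By analyticity, brackets of the fields $\partial_t^kY_i(0)$ span the same spaces. Hence the homogeneous dimension does not depend on $\tau$, and $Y$ is generating at $x$ if and only if $\partial_t,Y_1,\dots,Y_m$ are bracket generating at $(0,x)$.

Given integer weights $1\le d_1\le\dots\le d_n$, set $\delta_\theta q:=(\theta^{d_l}q_l)_l$ and $\|q\|:=\sum|q_l|^{1/d_l}$. The monomial $q^\alpha$ has weight $\sum d_i\alpha_i$, and the field $q^\alpha\partial_l$ has order $\sum d_i\alpha_i-d_l$. Thus $W$ has order $\ge-1$ exactly when $\theta\delta_\theta^*W$ stays bounded as $\theta\to0$. A system is \emph{homogeneous} if $\theta\delta_\theta^*Y=Y$, and a diffeomorphism is homogeneous if it commutes with the dilations.

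We denote by $y\in\R^r$ the coordinates of weight one and by $y'$ those of weight two. We let $\cP$ be the space of polynomials of weight at most two and $\cP_2$ its homogeneous part of weight two. The \emph{affine} functions are those of the form $c+\xi\cdot y$, and $\xi$ is their \emph{slope}.

\begin{thm}[Privileged coordinates, {\cite[Chapter 2]{jean}}]\label{priv}
Let $V_1,\dots,V_n$ be an adapted frame at $x$, with lengths $d_1\le\dots\le d_n$. In the exponential chart $q\mapsto\exp(\sum q_lV_l)(x)$ all the fields $Y_i(t)$ have order $\ge-1$, and their parts of order $-1$ form a generating homogeneous system.
\end{thm}

The result is usually stated for finitely many fields. One applies it to those occurring in the frame together with any given $Y_i(t)$.

\subsection{Tame convergence}
Analytic functions $a_j$ converge \emph{tamely} on a compact set $S$ if $a_j=a(\cdot,\lambda_j)$, where $\lambda_j\to\lambda_\infty$ in some $\R^N$ and $a$ is analytic near $S\times\{\lambda_\infty\}$. Composition, local inversion, brackets and flows preserve tame convergence wherever they are defined for the limit. The next lemma is a form of Bautin's ideal argument.

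\begin{lem}\label{tame}
Let systems $W_j$ converge tamely to $W$ on $[0,\tau]\times\{0\}$, and let $\theta_j\to0$. Write $\theta_j\delta_{\theta_j}^*W_j=D_j+W_j'$, where $D_j$ collects the finitely many monomials of order $<-1$. Then $W_j'$ converges tamely on all compact sets to the part of order $-1$ of $W$. If the coefficients of $D_j$ are bounded on a subinterval $J$, they converge tamely on $[0,\tau]$. In particular, if they tend to $0$ on $J$, they do so on $[0,\tau]$.
\end{lem}

\begin{proof}
The field $W_j'$ is an analytic function of $(t,q,\lambda_j,\theta_j)$. A coefficient of $D_j$ has the form $\theta_j^{-k}a(t,\lambda_j)$. The germs $a(t,\cdot)$ at $\lambda_\infty$, $t\in J$, generate an ideal $I$, and finitely many of them, $a(t_i,\cdot)$, already generate it. Let $\mathfrak m$ be the maximal ideal. For each $N$, the class of $a(t,\cdot)$ modulo $I+\mathfrak m^N$ is analytic in $t$ and vanishes on $J$, hence on $[0,\tau]$. By Krull's intersection theorem, near each point $(t,\lambda_\infty)$ the function $a$ belongs to the ideal generated by the $a(t_i,\cdot)$. Cartan's Theorem B then gives $a(t,\lambda)=\sum a(t_i,\lambda)g_i(t,\lambda)$ with $g_i$ analytic near $[0,\tau]\times\{\lambda_\infty\}$. We add the bounded numbers $\theta_j^{-k}a(t_i,\lambda_j)$ to the parameters.
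\end{proof}

\subsection{Superharmonic functions on Carnot groups}\label{carnot}
Let $\G=\R^n$ be a Carnot group in exponential coordinates, with homogeneous dimension $Q$, and let $V_1,\dots,V_r$ be a basis of left invariant fields of its first layer. We denote by $B_R$ the Carnot--Carath\'eodory balls centred at $0$, and set $\nabla^2:=(V_aV_b)_{a,b\le r}$. Let $\cL:=\mathsf c\cdot\nabla^2=\sum\mathsf c_{ab}V_aV_b$, where the real matrix $\mathsf c$ has positive definite symmetric part.

A lower semicontinuous function $g\not\equiv+\infty$ from a domain to $(-\infty,+\infty]$ is \emph{superharmonic} if
\begin{equation}\label{e:visc}
\cL\phi(q)\le0\quad\text{whenever $\phi$ is smooth and $g-\phi$ has a finite local minimum at $q$.}
\end{equation}

\begin{lem}\label{mean}
There is a smooth probability density $\mathsf K$ supported in $\overline B_1$ such that, with $g^\rho(q):=\int g(q\cdot\delta_\rho p)\mathsf K(p)\,dp$, the following holds.

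(i) A superharmonic $g$ is locally integrable, $-\cL g$ is a positive measure, $g^\rho\le g$, and $g^\rho\to g$ everywhere as $\rho\to0$. Moreover $\int_S(g-g^\rho)\le C\rho^2(-\cL g)(S\cdot\overline B_\rho)$ for compact $S$.

(ii) If the lower limit $g$ of superharmonic functions $g_j$ is superharmonic, then $g_j\to g$ in $L^1_{loc}$.
\end{lem}

\begin{proof}
If $Q\le2$, then $\cL$ is a Euclidean Laplacian and this is classical. Otherwise there is a function $\mathcal G$, smooth away from $0$ and homogeneous of degree $2-Q$, with $\cL^*\mathcal G=-\delta$ \cite{folland}. It is positive by the maximum principle \cite{bony}. Let $\Theta$ be smooth and convex, vanishing below $\max_{\partial B_1}\mathcal G$, with $\Theta'=1$ near $+\infty$ and $\Theta''>0$ on a long interval. Set $\mathsf N:=\Theta(\mathcal G)$. Then
\begin{equation*}
\cL^*\mathsf N=\mathsf K-\delta,\qquad \mathsf K:=\Theta''(\mathcal G)\sum\mathsf c_{ab}V_a\mathcal G\,V_b\mathcal G\ge0,
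\end{equation*}
so that $g-g^\rho=-\rho^2\int(\cL g)(\,\cdot\,\delta_\rho p)\mathsf N(p)\,dp$ for every distribution $g$. Since $\mathcal G$ is nowhere locally constant, $\mathsf K>0$ on a dense subset of a symmetric annulus. Hence $\mathsf K*\mathsf K>0$ near $0$.

Let $g$ be superharmonic. For large $\lambda$, the local infimal convolutions $\inf_{q'}\min(g(q'),k)+\lambda|q'q^{-1}|^2$ satisfy \eqref{e:visc} by left invariance. They are semiconcave, so they satisfy $\cL\le0$ in distributions, and they dominate their means. Letting $\lambda$ and then $k$ tend to infinity, we get $g\ge g^\rho\ge(g^\rho)^\rho$. So $g$ is integrable on a ball of locally uniform radius around each point where it is finite, and it is locally integrable by connectedness. The rest of (i) follows from monotone convergence, lower semicontinuity and the formula for $g-g^\rho$.

In (ii), the $g_j$ are locally uniformly bounded below and $(g-g_j)^+\to0$ in $L^1_{loc}$. Apply $g_j\ge g_j^\rho\ge(g_j^\rho)^\rho$ at points $q_j\to q$ with $g_j(q_j)\to g(q)$. This shows that $g_j$ is bounded in $L^1_{loc}$ and that its weak limit $\bar g$, a measure, satisfies $\bar g^\rho\le g$. Hence $\bar g\le g$, and the claim follows.
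\end{proof}

Let $\mathsf b_i(h,q)$ be $4^i$ times the distance in $L^2(B_{200})$ from $p\mapsto h(q\cdot\delta_{2^{-i}}p)$ to $\cP$. The next estimate combines \cite{rs} with a case of Dorronsoro's inequality, for which see \cite{dor,ryoo}.

\begin{lem}\label{flatcz}
For every smooth function $h$,
\begin{equation*}
\int_{B_5}\Big(|\nabla^2h|^2+\sum_{i\ge8}\mathsf b_i(h,\cdot)^2\Big)\le C\int_{B_{10}}\big((\cL h)^2+h^2\big).
\end{equation*}
\end{lem}

\begin{proof}
Let $\tilde h$ be the product of $h$ with a cutoff equal to $1$ on $B_6$ and supported in $B_7$. By the interior estimate of Rothschild and Stein \cite{rs}, $\|\nabla^2\tilde h\|_2^2$ is bounded by the right-hand side. Write $\tilde h=\sum_l h_l$, where $h_l$ has spectrum in $[4^l,4^{l+1})$ for $-\sum V_a^2$. Then $\|\nabla^3h_l\|_2\le C8^l\|h_l\|_2$ by \cite{folland}. The third order Poincar\'e inequality \cite{lu} gives
\begin{equation*}
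\|\mathsf b_i(h_l,\cdot)\|_2\le C\min\big(4^i\|h_l\|_2,\,2^{-i}\|\nabla^3h_l\|_2\big)\le C2^{-|i-l|}4^l\|h_l\|_2,
\end{equation*}
and Young's inequality concludes the proof.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%
\section{Properties of potentials}\label{potentials}

\begin{defi}[Potentials]
Let $Y$ be a system on $[0,\tau]\times U$ and let $f$ be continuous on $U$. A trajectory $\g$ is \emph{optimal} if, for each $t$, its restriction to $[0,t]$ maximizes $f(\tilde\g(0))-\cA(\tilde\g)$ among the trajectories $\tilde\g$ on $[0,t]$ ending at $\g(t)$. We call $f$ a \emph{potential} if from every point there starts an optimal trajectory which is defined on $[0,\tau]$ or is contained in no compact subset of $U$.
\end{defi}

The basic example is $f(x)=\min_y\,(g(y)+d(x,y)^2/2)$, for the system $X$ on $[0,1]\times M$. Every minimizing geodesic from $x$ to a minimizer $y$, run at constant speed with its minimal control, is optimal.

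Given an analytic function $\phi$, the method of characteristics solves
\begin{equation*}
\partial_tS=\tfrac12\sum(Y_iS)^2,\qquad S(0,\cdot)=\phi
\end{equation*}
locally and for a short time. If $\phi$ is small, it does so on all of $[0,\tau]$. Let $\Psi^\phi_t$ be the flow of $-\sum(Y_iS)Y_i$, and set $Y^\phi(t):=(\Psi_t^\phi)^*Y(t)$.

A curve $\g$ is a trajectory of $Y$ with control $w$ if and only if $\tilde\g(t):=(\Psi^\phi_t)^{-1}(\g(t))$ is a trajectory of $Y^\phi$ with control $v=w+YS$. In that case $\frac d{dt}S(t,\g)=\frac12|v|^2-\frac12|w|^2$, so on $[0,t]$
\begin{equation*}
f(\g(0))-\cA(\g)=(f-\phi)(\tilde\g(0))-\cA(\tilde\g)+S(t,\g(t)).
\end{equation*}
Hence potentials and optimal trajectories are preserved by restrictions, by analytic changes of coordinates, and by the three operations
\begin{equation}\label{e:ops}
(Y,f)\mapsto(Y^\phi,f-\phi),\quad (Y,f)\mapsto(\theta Y,\theta^{-2}f),\quad (Y,f)\mapsto(\theta Y(\theta\,\cdot),\theta^{-1}f).
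\end{equation}
Subtracting two solutions of the equation for $S$, and rescaling one, gives
\begin{equation}\label{e:group}
(Y^\phi)^{\phi'}=Y^{\phi+\phi'},\qquad (\theta Y)^{\theta^{-2}\phi}=\theta Y^\phi,
\end{equation}
and the flows compose accordingly. If $Y$ is generating then so is $Y^\phi$, because replacing $\partial_t$ by $\partial_t-\sum(Y_iS)Y_i$ preserves bracket generation in space-time.

\begin{defi}[Regular sets]\label{regular}
A point $x$ is \emph{regular} for $(Y,f)$ if there are an analytic function $\phi_x$ near $x$, and weighted analytic coordinates $q$ centred at $x$, such that $Y^{\phi_x}(t)$ has order $\ge-1$ for small $t$ and
\begin{equation}\label{e:regpoint}
(f-\phi_x)(q)\ge(f-\phi_x)(0)-C\|q\|^2\quad\text{near }0.
\end{equation}
We then write $\Phi_t(x)$ for the characteristic $\Psi_t^{\phi_x}(x)$, continued analytically in $t$. A compact set $A$ of regular points is \emph{regular} if there are $c$, $t_0>0$ such that $\Phi$ is defined and continuous on $[0,t_0]\times A$ and
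\begin{equation}\label{e:regset}
\vol(\Phi_t(A'))\ge c\vol(A')\quad\text{for all compact }A'\subset A\text{ and all }t\le t_0.
\end{equation}
\end{defi}

\begin{lem}\label{unique}
If $x$ is regular for $(X,f)$, then the only optimal trajectory starting at $x$ is the normal geodesic $t\mapsto\Phi_t(x)$.
\end{lem}

\begin{proof}
The curve $\Phi_t(x)$ is the normal geodesic with initial covector $-d\phi(x)$, where $\phi=\phi_x$. It exists for all times by completeness \cite{abb}. Let $w$ be its control, $\Psi_t$ the flow of $\sum w_i(t)X_i$, and $W(t):=\Psi_t^*X$. Since $\Psi_t$ transports the normal covector, $W_i(t)\phi(x)=-w_i(t)$.

For small $t$ we have $\Psi_t=\Psi_t^\phi\circ\Psi_t'$, where $\Psi'_t$ is the flow of a combination of the $X_i^\phi$ with coefficients vanishing at $x$. This combination has order $\ge0$, so $W(t)=(\Psi_t')^*X^\phi(t)$ has order $\ge-1$. By analyticity this remains true for all $t\in[0,1]$.

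Let $\g$ be optimal, with control $w+v$, and suppose that $v=0$ on $[0,t_1]$. For $t$ slightly larger than $t_1$, the curve $q(t):=\Psi_t^{-1}(\g(t))$ solves $\dot q=\sum v_iW_i$. With norms taken on $[t_1,t]$, we get
\begin{equation*}
\|q(t)\|\le C\|v\|_1,\qquad\phi(q(t))-\phi(x)=-\langle w,v\rangle+O(\|v\|_1^2).
\end{equation*}
Comparing $\g$ with $s\mapsto\Psi_s(q(t))$ gives $f(q(t))-f(x)\le-\langle w,v\rangle-\frac12\|v\|_2^2$. By \eqref{e:regpoint}, $\|v\|_2^2\le C\|v\|_1^2\le C(t-t_1)\|v\|_2^2$. So $v$ also vanishes a little beyond $t_1$, and therefore everywhere.
\end{proof}

\begin{thm}\label{key}
Let $f$ be a potential for $X$ which is locally Lipschitz for $d$. Every Borel set of positive volume contains a regular set of positive volume.
\end{thm}

Until the end of Section~\ref{density} we assume that $E\subset M$ is a counterexample. A \emph{local model} is a triple, formed by a system, a potential and a set, obtained from $(X,f,E)$ by finitely many restrictions, changes of coordinates and operations \eqref{e:ops}. By \eqref{e:group} these preserve regular points and conjugate the maps $\Phi_t$ by diffeomorphisms. So \emph{the set of a local model contains no regular set of positive measure}.

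%%%%%%%%%%%%%%%%%%%%%%%
\section{Selection of an extremal blow-up}\label{selection}

\subsection{Least dimension}
A \emph{blow-up} on $U$ is a sequence of local models $(Y_j,f_j,E_j)$ on a common $[0,\tau]\times U$, such that $Y_j\to Y$ tamely on compact sets and $|U\setminus E_j|\to0$. Let $\psi$ be the lower limit of the $f_j$. A \emph{contact point} is a point at which $Y$ is generating and $\psi$ has a finite local minimum.

Contact points exist. The measure $\vol$ is locally doubling for $d$ \cite{nsw}, so $E$ has a density point. In privileged coordinates at this point, the third operation in \eqref{e:ops} gives a blow-up
\begin{equation*}
\big(j^{-1}\delta_{1/j}^*X,\ j(f\circ\delta_{1/j}-f(0)),\ \delta_jE\big).
\end{equation*}
Its limit system is generating, and $\psi$ is locally bounded since $f$ is locally Lipschitz. Applying the first operation with $\phi=-\lambda|q|^2$, $\lambda$ large, creates a contact point.

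Let $Q$ be the \emph{least homogeneous dimension at any contact point of any blow-up}.

A sequence is \emph{conical} if it is a blow-up on every bounded set, $Y$ is homogeneous and generating, and $\psi\ge0=\psi(0)$. Take a contact point of dimension $Q$, pass to privileged coordinates there, and normalize $\psi(0)=0$. By Theorem~\ref{priv} and Lemma~\ref{tame}, the sequence
\begin{equation}\label{e:slow}
(\theta_j\delta_{\theta_j}^*Y_j,\ \theta_j^{-2}f_j\circ\delta_{\theta_j},\ \delta_{\theta_j}^{-1}E_j)
\end{equation}
is conical if $\theta_j\to0$ slowly enough. So we may fix a conical sequence $(Y_j,f_j,E_j)$, on an interval $[0,\tau_0]$, with limit system $Y_0$ and $\sum d_l=Q$.

\subsection{Extremal polynomial}
A \emph{zoom} consists of numbers $\theta_j\to0$, charts $\s_j$ converging tamely near $0$ to a homogeneous diffeomorphism, and polynomials $P_j\in\cP$ converging modulo constants to some $P\in\cP_2$. With $\kappa_j:=\s_j\circ\delta_{\theta_j}$, it produces the local models
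\begin{equation}\label{e:zoom}
\big(\theta_j\kappa_j^*Y_j^{P_j},\ \theta_j^{-2}(f_j-P_j)\circ\kappa_j,\ \kappa_j^{-1}E_j\big).
\end{equation}
We say that $P$ is \emph{admissible} if, for some zoom, these form a conical sequence on some time interval. One can always arrange that $\s_j\to\mathrm{id}$, by composing with a homogeneous diffeomorphism. One can then replace $\s_j$ by its Taylor polynomial of degree $d_n$ without changing the limits in \eqref{e:zoom}.

Suppose that $\s_j\to\mathrm{id}$. The map sending $P'\in\cP$ to the Taylor part of weight $\le2$ of $P'\circ\s_j$ tends to the identity of $\cP$. Inverting it gives linear bijections $\hat P\mapsto P_j'$ of $\cP$ such that, in $C^\infty_{loc}$,
\begin{equation}\label{e:lift}
\theta_j^{-2}P_j'\circ\kappa_j=\hat P+O(\theta_j|\hat P|),\qquad|P_j'|\le C|\hat P|.
\end{equation}
We call $P_j'$ the \emph{lift} of $\hat P$. It converges to the part of weight two of $\hat P$.

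\begin{lem}\label{compact}
The set of admissible polynomials is closed and contains $0$. There is $a>0$ such that the admissible $P=\alpha\cdot y'+\langle\Lambda y,y\rangle$ with $|\alpha|\le a$ and $\Lambda=\Lambda^t\ge-aI$ form a bounded set.
\end{lem}

\begin{proof}
By \eqref{e:slow}, $0$ is admissible. Let admissible $P^i$ converge to $P$, and realize them with polynomial charts tending to the identity. The systems $Y_j^{P'}$, for $P'$ near $P$, are defined on a common time interval. By Lemma~\ref{tame}, for each large $i$ the terms of order $<-1$ in \eqref{e:zoom} tend to $0$ on this interval. A slow diagonal sequence is a zoom, because its charts depend on finitely many parameters. It is conical by Lemma~\ref{tame}, with limit system $Y_0^P$.

Now let $P$ be as in the statement, and subtract the lift of $P$ from $P_j$. We obtain a zoom whose polynomials tend to $0$, so that its systems are defined on $[0,\tau_0]$. By \eqref{e:group} they converge to $Y_0$ for short times, hence on $[0,\tau_0]$ by Lemma~\ref{tame}. Its potentials $f_j'$ have a lower limit $\psi\ge P$ with $\psi(0)=0$.

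Set $\phi:=\alpha\cdot y'-a|y|^2-a|q|^4$, and choose $a$ so small that $Y_0^\phi$ exists near $0$ on $[0,\tau_0]$. The function $f_j'-\phi$ has local minimum points $q_j\to0$ with $f_j'(q_j)\to0$. After the first operation in \eqref{e:ops}, comparison with constant curves shows that the optimal trajectory from $q_j$ is constant. So before the operation it is the characteristic from $q_j$, on all of $[0,\tau_0]$. Since $d\phi(0)$ annihilates every $Y_{0,i}(t)$, this characteristic and its control tend to $0$. Optimality gives in the limit
\begin{equation*}
P(\g(0))\le\psi(\g(0))\le\tfrac12\|v\|_2^2
\end{equation*}
for every trajectory $\g$ of $Y_0$ with control $v$ and $\g(\tau_0)=0$. Here $y(\g(0))$ is a surjective linear function of $v$, and $|y'(\g(0))|\le C\|v\|_2^2$. Hence $\Lambda\le CI$.
\end{proof}

By the lemma, $\log\det(\Lambda+aI)+\log(a^2-|\alpha|^2)$ attains its maximum, among admissible polynomials with $\Lambda>-aI$ and $|\alpha|<a$, at some $P_0$. Let $\ell$ be its differential at $P_0$, extended to $\cP$ by $0$ on affine functions. Then
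\begin{equation}\label{e:elliptic}
\ell\big((\xi\cdot y)^2\big)>0\quad\text{for }\xi\ne0,
\end{equation}
and $\ell(P)\le C|P|^2$ whenever $P$ is small and $P_0+P$ is admissible.

\subsection{Cells}
We now normalize. Take a zoom realizing $P_0$ and replace $(Y_j,f_j)$ by $(Y_j^{P_j},f_j-P_j)$, on a shorter interval $[0,\tau]$. These systems converge tamely near $0$ to a homogeneous generating system $\hat Y$. Choose an adapted frame of $\hat Y$ at $0$ and take its exponential chart as coordinates. This change is homogeneous, so it preserves $\cP$, $\cP_2$, the affine functions and \eqref{e:elliptic}. For any system $Y$, let $V_l(Y)$ be the brackets formed with the same indices and times as this frame.

A \emph{cell} is a triple $T=(x,P,\theta)$, where $x\in\R^n$, $\theta>0$ and the class of $P\in\cP$ modulo constants are small. Its chart and its local model are
\begin{gather*}
\kappa_T(q):=\exp\Big(\sum\theta^{d_l}q_lV_l(Y_j^P)\Big)(x),\\
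Y_T:=\theta\kappa_T^*Y_j^P,\qquad f_T:=\theta^{-2}(f_j-P)\circ\kappa_T,\qquad E_T:=\kappa_T^{-1}E_j.
\end{gather*}
The \emph{defect} of $T$ is the maximum on $[0,\tau]$ of the absolute values of the coefficients of order $<-1$ of $Y_T$.

By \eqref{e:group}, the construction is \emph{transitive}. If $T'=(\kappa_T(q),P',\rho\theta)$, then $\kappa_T^{-1}\kappa_{T'}$ and the model of $T'$ are obtained from the model of $T$ by the same formulas, with the data
\begin{equation*}
\big(q,\ \theta^{-2}(P'-P)\circ\kappa_T,\ \rho\big).
\end{equation*}
In particular they depend continuously on $Y_T$ and on these data, and the exponential chart of $Y_T$ at $0$ is the identity. In the same way the charts of the chosen zoom can be replaced by charts of cells. So the choice of $P_0$ gives two properties.

(P1) There is a sequence of cells $T_*=(x_*,0,\theta_*)$, with $x_*\to0$ and $\theta_*\to0$, whose models form a conical sequence with limit system $\hat Y$.

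(P2) Suppose that the models of cells $(x_j,P_j,\theta_j)$ form a conical sequence, where $x_j\to0$, $\theta_j\to0$ and $P_j$ converges modulo constants to a small $P\in\cP_2$. Then $\ell(P)\le C|P|^2$.

Except when applying (P2), we only consider sequences of cells with $x\to0$, $\theta\to0$ and $P\to0$ modulo constants. If their defects are at most $\eta$, then by Lemma~\ref{tame} the systems $Y_T$ converge tamely to some $Y$, and $Y-\hat Y$ is a polynomial field of bounded degree with coefficients at most $\eta$.

\subsection{The limit group}
Let $B$ be a bounded domain containing $0$. For $Y$ close to $\hat Y$ and $q\in\overline B$, the fields $V_l(Y)$ form a frame at $q$, with exponential chart $\s_{Y,q}$. Moreover, for each smooth $\phi$ there is a unique $\hat P\in\cP$ with $(\phi-\hat P)\circ\s_{Y,q}=O(\|\cdot\|^3)$. Indeed both facts hold for $\hat Y$ near $0$, hence everywhere by dilation, and they are open conditions. We say that $\hat P$ \emph{osculates} $\phi$, and we set
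\begin{equation*}
\cL_Y\phi(q):=\ell(\hat P).
\end{equation*}
This is linear in $\phi$ and Lipschitz in $(Y,q)$. We fix $\eta_B>0$ so that all this applies, with room to spare, to the limits of cells with defect at most $\eta_B$.

\begin{lem}\label{viscosity}
Consider cells $T$ with defect at most $\eta_B$ and $|B\setminus E_T|\to0$. Let $Y$ be the limit of $Y_T$ and $\psi$ the lower limit of $f_T$.

(i) Let $\phi$ be a polynomial and $0<s\le s_\phi$. If $\psi-s\phi$ has a finite local minimum at $q\in B$, then $\cL_Y\phi(q)\le C_\phi s$. The constants $s_\phi$, $C_\phi$ do not depend on the cells.

(ii) If $\psi\ge0$ on $B$ and $\psi$ vanishes at a point of $B$, then $\psi=0$ on $B$, the frame $V_l(Y)$ is adapted at every point of $B$, and the defects tend to $0$.
\end{lem}

\begin{proof}
(i) The point $q$ is a contact point of the blow-up $(Y_T^{s\phi},f_T-s\phi,E_T)$. The frame $V_l(Y^{s\phi})$ has total length $Q$, so it is adapted at $q$ by the minimality of $Q$. Let $\s$ be its exponential chart and let $\hat P$ osculate $s\phi$ in this chart. Adding a constant to $f_T$, we may assume that $(\psi-s\phi)(q)=0$.

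As $\rho\to0$, the systems $\rho(\s\delta_\rho)^*Y^{s\phi}$ converge to a generating homogeneous system, and $\rho^{-2}(\hat P-s\phi)\circ\s\delta_\rho\to0$. By \eqref{e:group}, the systems $\rho(\s\delta_\rho)^*Y^{\hat P}$ have the same limit, so their exponential charts tend to the identity. Also, $\rho^{-2}(\psi-\hat P)\circ\s\delta_\rho$ vanishes at $0$ and is at least $-O(\rho)$ on bounded sets.

Write $T=(x,P,\theta)$ and let $P'$ be the lift of $\hat P$. By transitivity and Lemma~\ref{tame}, the cells $(\kappa_T(q),P+P',\rho_j\theta)$ give a conical sequence if $\rho_j\to0$ slowly. By (P2),
\begin{equation*}
s\,\cL_{Y^{s\phi}}\phi(q)=\ell(\hat P)\le C|\hat P|^2\le C_\phi s^2.
\end{equation*}
Since $Y^{s\phi}=Y+O(s)$, this proves (i).

(ii) Every point of $Z:=\{\psi=0\}\cap B$ is a contact point, so the frame is adapted there. Let a closed Euclidean ball $\{b\ge0\}\subset B$, with $b=R^2-|\cdot-q_0|^2$, meet $Z$ only at $q$. We claim that $V_a(Y)b(q)=0$ for $a\le r$.

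Otherwise $b^2$ is osculated at $q$ by the square of a nonconstant affine function. By \eqref{e:elliptic}, $\phi:=b+\lambda b^2$ then satisfies $\cL_Y\phi(q)>0$ for large $\lambda$. Let $q_s$ minimize $\psi-s\phi$ on a small closed ball around $q$ in which $\phi$ has the sign of $b$. Then $0\le\psi(q_s)\le s\phi(q_s)$, so $q_s\to q$ as $s\to0$. This contradicts (i).

As the frame is adapted at $q$, each $Y_i(t)$ is there a combination of $V_1(Y),\dots,V_r(Y)$. So it is orthogonal to all the exterior normals of $Z$. By Bony's invariance theorem \cite{bony}, $Z$ is invariant in $B$ under the flows of the $Y_i(t)$, and $Z=B$ by the Chow--Rashevskii theorem. In particular the frame is adapted at $0$. Its exponential chart is the identity, so $Y$ has no terms of order $<-1$ by Theorem~\ref{priv}.
\end{proof}

Apply (ii) to $T_*$ and to every $B$. The lower limit of $f_{T_*}$ vanishes identically, and the frame $V_l:=V_l(\hat Y)$ is adapted everywhere. So a bracket of length $k$ of the $\hat Y_i(t)$ can be written $\sum_{d_l\le k}c_lV_l$. The function $c_l$ is smooth and homogeneous of degree $d_l-k\le0$. It is therefore constant, and zero unless $d_l=k$.

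Thus the $V_l$ span a stratified Lie algebra. They make $\R^n$ a Carnot group $\G$ in exponential coordinates, on which they are left invariant. The operator $\cL:=\cL_{\hat Y}$ is left invariant and homogeneous of degree two. By \eqref{e:elliptic} it has the form $\mathsf c\cdot\nabla^2$ of Subsection~\ref{carnot}, whose notation we use from now on.

%%%%%%%%%%%%%%%%%%%%%%%
\section{A stopping time construction}\label{stopping}

We drop the index $j$. For a cell $T=(x,P_T,\theta)$ we set $RT:=\kappa_T(B_R)$ and $|T|:=\theta^Q$. The Jacobian of $\kappa_T$ is $(1+o(1))|T|$ in $C^\infty_{loc}$. From now on $P_T$ is affine, with slope $\xi_T$. The functions $y_T:=\theta^{-1}(y-y(x))\circ\kappa_T$ converge to $y$. Let $A_0:=\kappa_{T_*}(\overline B_1)$ and $\theta_k:=2^{-k}\theta_*$.

Choose $\e'\to0$ so slowly that
\begin{equation}\label{e:rootdens}
|RT_*\setminus E|=o(\e'|T_*|)\quad\text{for every }R.
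\end{equation}
A cell is \emph{dense} if $x\in A_0$, $|\xi_T|\le\theta_*$, $\theta\le\theta_*$ and $|B_2\setminus E_T|\le\e'$.

\begin{lem}\label{eps}
There is a sequence $\e\to0$ such that $f_{T_*}/\e$ has lower limit $0$, and such that the lower limit of $f_T/\e$ satisfies \eqref{e:visc} in $B_2$ for every sequence of dense cells with defect tending to $0$.
\end{lem}

\begin{proof}
Take a polynomial $\phi$ with rational coefficients and rational Euclidean balls $U'\Subset U\Subset B_2$ such that $\cL\phi>0$ on $\overline U$. By Lemma~\ref{viscosity}(i), there is $\eta>0$ with the following property. For each fixed $s\in(0,\eta]$, there is no sequence of dense cells with defect at most $\eta$ for which $\min_{\overline U}(f_T-s\phi)$ is attained in $U'$. (The constant term of $P_T$ can be used to make this minimum zero.) There are countably many such data. So if $\e\to0$ slowly enough, all these statements hold with $s=\e$, and $f_{T_*}/\e$ has lower limit $0$. A violation of \eqref{e:visc} could be made strict and approximated by such data.
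\end{proof}

Set $g_T:=f_T/\e$. A cell is \emph{good} if it is dense, $g_T\ge-1$ on $B_2$ and $\inf_{B_1}g_T\le1$. By transitivity from $T_*$, there is $K_0\to\infty$ such that all the cells $(x,0,\theta_k)$ with $x\in A_0$ and $k\le K_0$ are good.

A \emph{chain} at $x\in A_0$ is a finite or infinite sequence of good cells $T_k=(x,P_k,\theta_k)$, $k=0,1,\dots$, such that
\begin{equation*}
P_k=0\ \text{ for }k\le K_0,\qquad|\xi_{T_k}-\xi_{T_{k-1}}|\le\sqrt\e\,\theta_k.
\end{equation*}
We call $T_k$ a \emph{chain cell} of level $k$. Levels may depend on $j$.

\begin{lem}\label{chains}
(i) For chain cells $T$, we have $Y_T\to\hat Y$, and the lower limit of $g_T$ is superharmonic on $\G$.

(ii) Fix $R\ge1$ and $i\ge0$. Let $T$, $T'$ be chain cells of levels $k$, $k+i$ with $RT\cap RT'\neq\emptyset$. Then, in $C^\infty_{loc}$, $\kappa_T^{-1}\kappa_{T'}$ converges to a left translation composed with $\delta_{2^{-i}}$, and $(P_{T'}-P_T)\circ\kappa_T=O(\e\theta_k^2)$.
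\end{lem}

\begin{proof}
For bounded levels both claims follow by transitivity from $T_*$, and the lower limit of $g_T$ is $0$. By Lemma~\ref{viscosity}(ii), good cells with defect at most $\eta_{B_2}$ have defect tending to $0$. Suppose that $T_k$ is the first cell of a chain with a larger defect. Then $Y_{T_{k-1}}\to\hat Y$. Since the two slopes differ by $o(\theta_k)$, transitivity gives $Y_{T_k}\to\hat Y$, a contradiction. So $Y_T\to\hat Y$ for all chain cells, and the lower limit of $g_T$ is superharmonic on $B_2$ by Lemma~\ref{eps}.

For consecutive cells of a chain, $\kappa:=\kappa_{T_{k-1}}^{-1}\kappa_{T_k}$ tends to $\delta_{1/2}$. In particular $RT_k\subset RT_{k-1}$. We have $g_{T_k}=4g_{T_{k-1}}\circ\kappa+a$, where $a$ is an affine function of $y_{T_k}$. If $a$ were unbounded, it would tend uniformly to $+\infty$ or to $-\infty$ on some ball in $B_2$. This is impossible, since both lower limits are bounded below and finite almost everywhere on $B_2$. This proves (ii) along a chain. For a cell of unbounded level, comparison with its predecessor $i$ levels above shows that the lower limit is superharmonic on $B_{2^i}$ for every $i$. This proves (i).

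It remains to compare two chains $(T_l)$, $(T_l')$, at $x$ and $x'$, with $RT_k\cap RT_k'\ne\emptyset$. The same intersection is then nonempty at all levels $l\le k$. We claim that $|\xi_{T_l}-\xi_{T_l'}|\le\sqrt\e\,\theta_l$ and $x'\in(2R+1)T_l$ for $l\le k$. At the first level where this fails, we still have $|\xi_{T_l}-\xi_{T'_l}|\le4\sqrt\e\,\theta_l$ and $x'\in(4R+3)T_l$. By transitivity $\kappa_{T_l}^{-1}\kappa_{T_l'}$ tends to a left translation, so $x'\in(2R+1)T_l$. The argument of the previous paragraph gives $(P_{T_l'}-P_{T_l})\circ\kappa_{T_l}=O(\e\theta_l^2)$. So the claim does not fail, and the same reasoning at level $k$ gives (ii).
\end{proof}

We may thus measure distances in the chart of any nearby chain cell of comparable level, with errors $o(1)$. Summing (ii) along a chain, we also get, for $T$ of level $k$ and $T'$ of any level $\ge k$ with $5T'\cap100T\neq\emptyset$,
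\begin{equation}\label{e:telescope}
|\xi_{T'}-\xi_T|\le C\e\theta_k,\qquad|P_{T'}-P_T|\le C\e\theta_k^2\ \text{ on }5T'.
\end{equation}

\subsection{The surviving set}
We define compact sets $A_0\supset A_1\supset\cdots$, and a chain $T_0(x),\dots,T_k(x)$ at each $x\in A_k$. Let $Z_k$ be the set of $x\in A_k$ whose chain cannot be extended. Set
\begin{equation*}
A_{k+1}:=A_k\setminus\bigcup_{x\in Z_k}10\,T_k(x),
\end{equation*}
and choose an extension at each point of $A_{k+1}$. Let $A_\infty:=\bigcap A_k$. Our aim is to show that $A_\infty$ is regular and fills almost all of $A_0$. Fix $K\ge K_0$ with $|A_K\setminus A_\infty|=o(|T_*|)$.

For $k<K$, let $\cZ_k$ be a maximal family of cells $T_k(x)$, $x\in Z_k$, whose sets $6T$ are disjoint. Then
\begin{equation}\label{e:removed}
|A_0\setminus A_K|\le C\sum_{k<K}\sum_{T\in\cZ_k}|T|.
\end{equation}
Set $\cZ_K:=\emptyset$. For $k\le K$, extend $\cZ_k$ to a maximal family $\cD_k$ of cells $T_k(x)$, $x\in A_k$, whose sets $\frac13T$ are disjoint. The sets $1T$ cover $A_k$. For fixed $R$, the sets $RT$ have bounded overlap. For $k>K$ let $\cD_k:=\emptyset$.

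Fix a cutoff $\chi$ equal to $1$ on $B_{4.5}$ and supported in $B_5$. Order $\cD_k$ with the cells of $\cZ_k$ first, and set
\begin{equation*}
\chi_T:=(\chi\circ\kappa_T^{-1})\prod_{T'<T}(1-\chi\circ\kappa_{T'}^{-1}),\quad\omega_k:=\sum_{T\in\cD_k}\chi_T,\quad\varphi_T:=\chi_T(1-\omega_{k+1}).
\end{equation*}
These functions have bounded derivatives in the charts of level $k$. We have $\omega_k=1$ on $3T_k(x)$ for every $x\in A_k$. So $\omega_k=1$ on the $0.3$-neighbourhood of $\spt\omega_{k+1}$, measured at level $k$. It follows that:
\begin{itemize}
\item the sum of all the $\varphi_T$ is $\omega_0$;
\item $\varphi_T=1$ on $2T$ if $T\in\cZ_k$;
\item if $T\in\cD_k$, the $0.1$-neighbourhood of $\spt\varphi_T$ meets boundedly many supports $\spt\varphi_{T'}$, all of level $k-1$, $k$ or $k+1$. We write $T'\sim T$ for these cells.
\end{itemize}

Call $T\in\cD_k$ a \emph{boundary cell} if $\omega_{k+1}$ is not identically $1$ on $100T$. This includes all cells with $\varphi_T\not\equiv0$. For a boundary cell of level $k\ge6$, the set $101T$ contains a ball of radius $0.1$ on which $\omega_{k-6}-\omega_{k+2}=1$. Summing over $k$ gives
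\begin{equation}\label{e:boundary}
\sum_{T\text{ boundary}}|T|\le C|T_*|.
\end{equation}

\subsection{The glued function}
For each chain cell choose a superharmonic function $G_T$ on $\G$ whose distance to $g_T$, in a metric for the convergence of epigraphs, is within $1/j$ of the least possible. (Here $g_T$ is extended by $+\infty$ outside a closed ball of radius tending to infinity.) By Lemmas~\ref{chains} and~\ref{mean}(ii), along every sequence of chain cells $G_T$ converges in $L^1_{loc}$ to the lower limit of $g_T$.

Let $\rho\le1/100$ be a constant, to be fixed in Section~\ref{density}. We define a smooth function
\begin{equation*}
F:=\sum_k\sum_{T\in\cD_k}\varphi_T\,\big(P_T+\e\theta_k^2\,G_T^\rho\circ\kappa_T^{-1}\big).
\end{equation*}
For a function $H$ and $T\in\cD_k$ we write $H_T:=\theta_k^{-2}(H-P_T)\circ\kappa_T$.

\begin{lem}\label{glued}
Let $T\in\cD_k$. Then $F_T=O(\e)$ on $B_{100}$. For fixed $i$, each derivative of $F_T$ is $O(\e)$ on $B_{100}\setminus\kappa_T^{-1}(\spt\omega_{k+i})$. Moreover $\sup|F|=o(\e\theta_*^2)$.
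\end{lem}

\begin{proof}
Only levels $\ge k-6$ contribute on $100T$, and $\omega_0=1$ there unless $k\le5$, in which case $P_T=0$. So the first claim follows from \eqref{e:telescope}, and the second from Lemma~\ref{chains}(ii). For the third, $|P_{T'}|\le C\e\theta_{K_0}^2$ on $5T'$ for every chain cell, by \eqref{e:telescope}. Also $4^{-k}G_T^\rho\to0$ locally uniformly along every sequence, because $G_T\to0$ at bounded levels.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%
\section{A Calder\'on--Zygmund estimate}\label{czsection}

The geometry of the cells is that of $\G$ over any bounded range of levels, but it turns with the slope $\xi_T$ from one range to the next. We therefore need a Hessian which follows the slope. In this section constants may depend on $\rho$.

For small $\xi\in\R^r$ let $V^\xi:=(V_a(Y_j^{\xi\cdot y}))_{a\le r}$. Given a smooth function $H$, we define its slope field $\xi(\cdot)$ and its Hessian $z[H]$ by
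\begin{equation}\label{e:slope}
V^{\xi}(H-\xi\cdot y)(p)\big|_{\xi=\xi(p)}=0,\qquad z[H](p):=\big((V_a^{\xi(p)}\xi_b)(p)\big)_{a,b\le r}.
\end{equation}
In the chart of a chain cell $T$ of scale $\theta$, put $\xi=\xi_T+\theta\zeta$. By \eqref{e:group}, the formulas \eqref{e:slope} keep their form, with $Y_T$, $y_T$, $H_T$, $\zeta$ in place of $Y_j$, $y$, $H$, $\xi$.

Recall that $Y_T\to\hat Y$, $y_T\to y$ and $V_ay_b=\delta_{ab}$. So wherever $H_T=O(\e)$ in $C^3$, the implicit function theorem gives a unique solution with $|\zeta|\le\sqrt\e$, and this solution is $O(\e)$. It is a smooth function of the point and of $dH_T$, whose linearization at $H_T=0$ tends to $(V_aH_T)_a$. For two such functions $H$, $H'$, with $h:=H_T'-H_T$, we obtain in the chart
\begin{equation}\label{e:linear}
\begin{gathered}
\|\zeta'-\zeta\|_{C^1}+\|z[H']-z[H]\|_{C^1}\le C\|h\|_{C^3},\\
z[H']-z[H]=\nabla^2h+o(\|h\|_{C^2}).
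\end{gathered}
\end{equation}
By Lemma~\ref{chains}(ii), nearby cells of comparable levels select the same solution. Hence $z:=z[F]$ is defined everywhere: we use the cell $T$ near $\spt\varphi_T$, and $\xi=0$ outside $\spt\omega_0$. It satisfies $z=O(\e)$ and
\begin{equation}\label{e:zF}
z\circ\kappa_T=\nabla^2F_T+o(\e)\quad\text{on }\kappa_T^{-1}(\spt\varphi_T).
\end{equation}

\begin{prop}\label{cz}
We have
\begin{equation*}
\int z=o(\e|T_*|)\qquad\text{and}\qquad\int|z|^2\le C\int(\mathsf c\cdot z)^2+o(\e^2|T_*|).
\end{equation*}
\end{prop}

We first smooth $F$ at each level. For $T\in\cD_k$, let $P_T^*\in\cP$ minimize the norm of $(F-P)\circ\kappa_T$ in $L^2(B_5)$. Let $b_T$ be the distance in $L^2(B_{100})$ from $F_T$ to $\cP\circ\kappa_T$. Set
\begin{equation*}
\beta_T:=b_T+\e\sqrt{\theta_k}+\e\,\mathbf 1_{\{T\text{ boundary}\}},\qquad\Sigma_k:=\sum_{T\in\cD_k}\beta_T^2|T|,\qquad\Sigma:=\sum_k\Sigma_k.
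\end{equation*}
Then $\beta_T=O(\e)$ and, by \eqref{e:boundary},
\begin{equation}\label{e:Sigma}
\Sigma\le3\sum_Tb_T^2|T|+C\e^2|T_*|.
\end{equation}
Define
\begin{equation*}
F^k:=\sum_{T\in\cD_k}\chi_TP_T^*+(1-\omega_k)F,
\end{equation*}
so that $F^k=F$ for $k>K$.

By \eqref{e:lift}, the spaces $\cP\circ\kappa_T$ converge to $\cP$, so the $L^2$ and $C^3$ norms on fixed balls are uniformly equivalent on them. If $T'$ has level $k+i$ and $5T'$ meets $10T$, it follows that $\theta_k^{-2}(P^*_{T'}-P_T^*)\circ\kappa_T$ has norm at most $C_ib_T$. Together with Lemma~\ref{glued}, used when $T$ is a boundary cell, this gives
\begin{equation}\label{e:close}
\|\theta_k^{-2}(F^l-P_T^*)\circ\kappa_T\|_{C^3(B_{10})}\le C\beta_T\qquad\text{for }l=k,\,k+1.
\end{equation}
In particular the slope field $\xi^k$ and the Hessian $z^k$ of $F^k$ are defined everywhere, through the cells of level $k$ on $\spt\omega_k$, and $z^k=O(\e)$. By the last claim of Lemma~\ref{glued},
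\begin{equation}\label{e:top}
z^k=o(\e)\ \text{ and }\ b_T=o(\e)\qquad\text{at bounded levels.}
\end{equation}

The polynomials $P_T^*$ are smooth in the original coordinates, and not only in the chart of $T$. Indeed $|P_T^*-P_T|\le C\e$ in $\cP$, by \eqref{e:lift}. For small $P\in\cP$ the implicit function theorem solves \eqref{e:slope} in a fixed neighbourhood of $0$, and the slope field of $P_T$ is constant. So the slope field $\xi^*$ and the Hessian $z^*$ of $P_T^*$ satisfy, in the original coordinates,
\begin{equation}\label{e:smooth}
|D\xi^*|+|Dz^*|\le C\e.
\end{equation}

The next lemma says that the increments of $z^k$ are almost orthogonal.

\begin{lem}\label{orth}
We have $|\int(z^{l+1}-z^l)|\le C\Sigma_l+C\e\theta_l|T_*|$. For a fixed linear map $L$ and $k\le l$,
\begin{equation*}
\Big|\int Lz^k\cdot L(z^{l+1}-z^l)\Big|\le C2^{k-l}\sqrt{\Sigma_k\Sigma_l}+o(1)\Sigma_l.
\end{equation*}
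\end{lem}

\begin{proof}
Let $W^l$ denote the fields $p\mapsto V^{\xi^l(p)}(p)$. Then
\begin{equation*}
z^{l+1}-z^l=W^l(\xi^{l+1}-\xi^l)+(W^{l+1}-W^l)\xi^{l+1},
\end{equation*}
and both terms are supported in $\spt\omega_l$. Let $T\in\cD_l$. By \eqref{e:linear} and \eqref{e:close}, the fields $\xi^l$, $\xi^{l+1}$ and $\xi^*$ differ on $5T$ by $O(\theta_l\beta_T)$, in the $C^1$ norm of the chart.

Computing in the chart, we get $(W^{l+1}-W^l)(\xi^{l+1}-\xi^*)=O(\beta_T^2)$. Computing in the original coordinates, we get $(W^{l+1}-W^l)\xi^*=O(\e\theta_l\beta_T)=O(\beta_T^2)$ from \eqref{e:smooth}. So the second term is $O(\beta_T^2)$. Comparing $W^l$ with $V^{\xi^*}$ in the same way gives $\operatorname{div}W^l=O(1+\beta_T/\theta_l)$. We integrate the first term by parts against a smooth function $\Theta$ and find
\begin{equation*}
\Big|\int\Theta\,(z^{l+1}-z^l)\Big|\le C\sum_{T\in\cD_l}\Big(\theta_l\beta_T\int_{5T}|W^l\Theta|+\|\Theta\|_\infty(\beta_T^2+\theta_l\beta_T)|T|\Big).
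\end{equation*}

The choice $\Theta=1$ gives the first claim. For the second, let $\Theta$ be a component of $z^k$. Then $\|\Theta\|_\infty\le C\e$, and $\e\theta_l\beta_T\le\sqrt{\theta_l}\,\beta_T^2$, so the last term contributes $o(1)\Sigma_l$. A point of $5T$ lies in $5T'$ for some $T'\in\cD_k$. By \eqref{e:telescope}, $\theta_kW^l$ is bounded at this point in the chart of $T'$. Then \eqref{e:linear}, \eqref{e:close} and \eqref{e:smooth} give $|W^l\Theta|\le C\beta_{T'}/\theta_k$. We conclude by the Cauchy--Schwarz inequality.
\end{proof}

Over a bounded range of levels we can use the estimate on $\G$.

\begin{lem}\label{block}
Fix $N\ge1$ and set $\Delta^k:=z^{k+N}-z^k$. With $C$ independent of $N$,
\begin{equation*}
\int|\Delta^k|^2+\sum_{l=k}^{k+N-1}\sum_{T\in\cD_l}b_T^2|T|\le C\int(\mathsf c\cdot\Delta^k)^2+C(\Sigma_k+\Sigma_{k+N})+o(1)\sum_{l=k}^{k+N}\Sigma_l.
\end{equation*}
\end{lem}

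\begin{proof}
For $T\in\cD_k$ set $h:=\theta_k^{-2}(F^{k+N}-P_T^*)\circ\kappa_T$. Let $\bar\beta_T$ be the largest $\beta_{T'}$ over the cells of levels $k,\dots,k+N$ such that $5T'$ meets $10T$. If $\omega_{k+N}\not\equiv1$ on $10T$, one of these is a boundary cell, and $\bar\beta_T\ge\e$. So, as in \eqref{e:close}, $\|h\|_{C^3(B_{10})}\le C_N\bar\beta_T$. Also $\sum_T\bar\beta_T^2|T|\le C_N\sum_{l=k}^{k+N}\Sigma_l$. By \eqref{e:linear} and \eqref{e:close},
\begin{equation}\label{e:b1}
|\Delta^k\circ\kappa_T-\nabla^2h|\le C\beta_T+o(\bar\beta_T)\quad\text{on }B_{10}.
\end{equation}
By the definition of $P_{T'}^*$,
\begin{equation}\label{e:b2}
\int|F-F^{k+N}|^2\le C\theta_{k+N}^4\Sigma_{k+N},\quad\text{hence}\quad\sum_{T\in\cD_k}|T|\int_{B_{10}}h^2\le C(\Sigma_k+\Sigma_{k+N}).
\end{equation}

Let $T'\in\cD_l$, $k<l<k+N$, and choose $T\in\cD_k$ such that $1T$ contains its centre. If $l<k+8$, then $b_{T'}\le Cb_T$. Otherwise, since $\cP\circ\kappa_T\to\cP$, we have for every $q\in\kappa_T^{-1}(\frac13T')$
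\begin{equation*}
b_{T'}^2\le C\,\mathsf b_{l-k}(h,q)^2+o(\bar\beta_T^2)+\frac C{\theta_l^4|T'|}\int_{100T'}|F-F^{k+N}|^2.
\end{equation*}
We integrate over the sets $\frac13T'$, which are disjoint at each level, and sum. The last terms contribute at most $C\Sigma_{k+N}$ by \eqref{e:b2}. Since $\Delta^k$ is supported in the union of the sets $5T$, the result follows from Lemma~\ref{flatcz}, \eqref{e:b1} and \eqref{e:b2}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{cz}]
Fix $N$ and $0\le k_0<N$, and let $k$ run through $k_0,k_0+N,k_0+2N,\dots$ For a linear map $L$,
\begin{equation*}
\sum_k\int|L\Delta^k|^2=\int|Lz|^2-\int|Lz^{k_0}|^2-2\sum_k\int Lz^k\cdot L\Delta^k.
\end{equation*}
We sum Lemma~\ref{block} over these $k$, and use this identity for $Lz=z$ and for $Lz=\mathsf c\cdot z$. The cross terms are estimated by Lemma~\ref{orth}, and the levels up to $k_0$ by \eqref{e:top}. Then we average over $k_0$. Each level starts a block for exactly one value of $k_0$, so
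\begin{equation*}
\int|z|^2+\sum_Tb_T^2|T|\le C\int(\mathsf c\cdot z)^2+\Big(\frac CN+o(1)\Big)\Sigma+o(\e^2|T_*|).
\end{equation*}
For large $N$, this inequality, \eqref{e:Sigma} and $z=O(\e)$ give $\Sigma\le C\e^2|T_*|$. Since $N$ is arbitrary, the second claim follows. The first is obtained by summing the first estimate of Lemma~\ref{orth} and using \eqref{e:top}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%
\section{Density of regular sets}\label{density}

\begin{prop}\label{large}
We have $|A_0\setminus A_\infty|=o(|T_*|)$.
\end{prop}

\begin{proof}
In this proof $T$ ranges over the cells with $\varphi_T\not\equiv0$. Their total volume is $O(|T_*|)$ by \eqref{e:boundary}. We call a family of them negligible if its total volume is $o(|T_*|)$. On $\{\omega_1\neq1\}$ we have $z=o(\e)$, and $G_T\to0$ at level $0$, so this level can be ignored. Set
\begin{equation*}
m_T:=\int\varphi_T\circ\kappa_T\ d(-\cL G_T)\ge0.
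\end{equation*}

\textit{Step 1: the masses $m_T$ are small.} The means $g\mapsto g^\rho$ commute with left translations and fix affine functions. So Lemma~\ref{chains}(ii) gives, in $C^2$ on $S_T:=\kappa_T^{-1}(\spt\varphi_T)$,
\begin{equation}\label{e:FT}
F_T/\e=\sum_{T'\sim T}(\varphi_{T'}\circ\kappa_T)\,G_T^{\rho_{T'}}+o(1),\qquad\rho_{T'}\in\{\rho/2,\rho,2\rho\}.
\end{equation}
It also shows that the mass of $-\cL G_T$ on the $0.1$-neighbourhood of $S_T$ is at most $C\sum_{T'\sim T}m_{T'}+o(1)$. By Lemma~\ref{mean}(i),
\begin{equation*}
\int_{S_T}|F_T/\e-G_T|\le C\rho^2\sum_{T'\sim T}m_{T'}+o(1).
\end{equation*}
Using \eqref{e:zF} and moving $\cL$ onto $\varphi_T\circ\kappa_T$, we obtain
\begin{equation*}
\frac1{\e|T|}\int\varphi_T\,\mathsf c\cdot z\le-m_T+C\rho^2\sum_{T'\sim T}m_{T'}+o(1),
\end{equation*}
where $C$ does not depend on $\rho$. We multiply by $|T|$, sum over $T$, and use $\int z=o(\e|T_*|)$. Fixing $\rho$ small enough, we get $\sum m_T|T|=o(|T_*|)$.

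\textit{Step 2: the Hessian is small.} Outside a negligible family, $\sum_{T'\sim T}m_{T'}=o(1)$ uniformly. Take a sequence of the remaining cells, and let $g$ be the lower limit of $g_T$. Then $\cL g=0$ on the $0.05$-neighbourhood of the limit of the sets $S_T$. So near this limit $g$ is smooth and equals the three means in \eqref{e:FT}. Hence
\begin{equation}\label{e:zg}
z\circ\kappa_T/\e-\nabla^2g\to0\quad\text{uniformly on }S_T.
\end{equation}
In particular $\mathsf c\cdot z=o(\e)$ outside a set of measure $o(|T_*|)$. As $z=O(\e)$ everywhere, Proposition~\ref{cz} gives $\int|z|^2=o(\e^2|T_*|)$.

\textit{Step 3: few chains stop.} The sets $2T$, $T\in\bigcup\cZ_k$, are disjoint, and $\varphi_T=1$ on them. After discarding another negligible family, $\int_{2T}|z|^2=o(\e^2|T|)$ for all these cells. By \eqref{e:zg}, along any sequence of them the lower limit $g$ is affine on $B_2$, say $g=c+\zeta\cdot y$.

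Add $\e\theta_k^2(c+\zeta\cdot y_T)\circ\kappa_T^{-1}$ to $P_T$ and halve the scale. The resulting cell $T'$ satisfies the slope condition for chains, and $g_{T'}$ has lower limit $0$ on $B_4$. Since the chain cannot be extended, $T'$ is not dense. Therefore $|2T\setminus E|\ge C^{-1}\e'|T|$. By \eqref{e:rootdens} these cells also form a negligible family. We conclude by \eqref{e:removed} and the choice of $K$.
\end{proof}

\begin{prop}\label{isregular}
The set $A_\infty$ is regular for $(Y_j,f_j)$.
\end{prop}

\begin{proof}
The estimates of Lemma~\ref{chains} are uniform over all chain cells, so we may fix $j$ and let the level tend to infinity. For $x\in A_\infty$, the slopes of the cells $T_k(x)$ converge to some $\xi(x)$, with error at most $C\e\theta_k$. By \eqref{e:telescope}, $\xi$ is continuous on $A_\infty$.

Set $\phi_x:=\xi(x)\cdot y$ and $T_k':=(x,\phi_x,\theta_k)$. By transitivity, the systems $Y_{T_k'}$ are bounded uniformly in $k$. So $Y_j^{\phi_x}$ has order $\ge-1$ in its exponential chart at $x$. Let $a_k$ be the infimum of $f_j-\phi_x$ on $2T_k'$. The set $2T'_k$ contains $1T_k(x)$, and $2T'_{k-1}=4T'_k\subset5T_k(x)$. On $B_5$ the functions $g_{T_k(x)}$ are uniformly bounded below, by Lemma~\ref{chains}(i). Hence $a_k-a_{k-1}\le C\e\theta_k^2$. Since $a_k\to(f_j-\phi_x)(x)$ by continuity, \eqref{e:regpoint} holds. Thus $x$ is regular, and $\Phi_t(x)=\Psi_t^{\phi_x}(x)$ is continuous on $[0,\tau]\times A_\infty$.

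Let $A'\subset A_\infty$ be compact and let $t\le\tau$. For each $k$, take a maximal family of cells $T=T_k(x)$, $x\in A'$, whose sets $\frac13T$ are disjoint. Their total volume is at least $c|A'|$. We claim that the sets $\Psi_t^{P_T}(\frac14T)$ are disjoint.

Given two centres $x\ne x'$, let $l\le k$ be the last level at which $10T_l(x)$ meets $10T_l(x')$. In the chart of $T_l(x)$, the sets $\frac14T_k(x)$ and $\frac14T_k(x')$ lie in $B_{22}$, at distance at least $1/10$ from each other. For either of the two cells $T$, the map $(\Psi_t^{P_{T_l(x)}})^{-1}\circ\Psi_t^{P_T}$ is within $O(\e)$ of the identity in this chart, by \eqref{e:group} and \eqref{e:telescope}. The claim follows.

The Jacobian of $\Psi_t^{P_T}$ is at least $1/2$, so the union of these sets has measure at least $c|A'|$. As $k\to\infty$, it is eventually contained in any neighbourhood of the compact set $\Phi_t(A')$. This gives \eqref{e:regset}.
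\end{proof}

\begin{proof}[Proof of Theorem~\ref{key}]
By Proposition~\ref{large} and \eqref{e:rootdens}, $A_\infty\cap E_j$ has positive measure. By Proposition~\ref{isregular}, its compact subsets are regular. This is impossible in a local model.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%
\section{Solution to Monge's problem}\label{conclusion}

\begin{proof}[Proof of Theorem~\ref{raythm}]
For rational $a>0$, let $\cT_a^+$ be the closed set of points $x$ such that $x\succeq y$ for some $y$ with $d(x,y)=a$. Let $\cT^+$ be the union of these sets, and define $\cT^-$ likewise from $-u$. The function
\begin{equation*}
f_a(x):=\min_y\big(a\,u(y)+\tfrac12d(x,y)^2\big)
\end{equation*}
is a locally Lipschitz potential for $X$. For $x\in\cT_a^+$, the minimizers are exactly the points $y$ just described.

By Theorem~\ref{key}, countably many regular sets of $f_a$ cover almost all of $M$. By Lemma~\ref{unique}, for almost every $x$ and every rational $a$, at most one geodesic of length $a$ leaves $x$ with $u$ decreasing at unit rate, and it is normal. Normal geodesics are analytic. So for almost every $x\in\cT^+$, the set $\{y;\ x\succeq y\}$ is a single normal arc. The symmetric statement holds on $\cT^-$.

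We claim that every Borel set $A\subset\cT^+$ of positive volume contains a point $x'$ such that
\begin{equation}\label{e:recurrence}
\{u(x);\ x\in A,\ x\succeq x'\}\ \text{ has positive Lebesgue measure.}
\end{equation}
We may assume that $A\subset\cT_a^+$ is a regular set for $f_a$. The set $\Phi_t(A)$ lies in the $at$-neighbourhood of the compact set $A$. So \eqref{e:regset} gives $\vol(\Phi_t(A)\cap A)>0$ for all small $t$. By Fubini's theorem, some $x'\in A$ belongs to $\Phi_t(A)$ for a set of times of positive measure. This is \eqref{e:recurrence}.

The claim shows that $\cT^+\setminus\cT^-$ is null, and by symmetry so is $\cT^-\setminus\cT^+$. Hence there is a $\s$-compact set $\cT_1$, of full measure in $\cT$, at whose points both arcs are nontrivial and normal. For $x\in\cT_1$ their union $R(x)$ is a minimizing geodesic, totally ordered by $\succeq$. If $x'\in R(x)\cap\cT_1$, then $R(x)\subset R(x')$, and equality follows by symmetry. If moreover $x'\neq x$, then $R(x)$ is the union of two overlapping normal arcs, so it is normal by analyticity.

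Let $\cT_0$ be the $\s$-compact set of points of $\cT_1$ which are related to another point of $\cT_1$. By the claim, $\cT_1\setminus\cT_0$ is null. This proves (i), and (ii) is the claim itself.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
Let $u$ be given by Theorem~\ref{otfacts}(i). Let $\pi\in\Pi_2(\mu,\nu)$, and let $\Gamma$ be given by Lemma~\ref{monotone}. Suppose that the points with two different partners in $\Gamma$ form a set of positive $\mu$-measure. They belong to $\cT$. For those in $\cT_0$, the two partners lie on one ray, so $u$ takes different values at them. Hence there is a rational $c$ such that the Borel set
\begin{equation*}
A:=\{x\in\cT_0;\ u(y_1)<c<u(y_0)\text{ for some }(x,y_0),\,(x,y_1)\in\Gamma\}
\end{equation*}
has positive $\mu$-measure, and therefore positive volume.

By Theorem~\ref{raythm}(ii), $A$ contains two distinct points $x\succeq x'$. Choose $(x,y)$, $(x',y')\in\Gamma$ with $u(y)<c<u(y')$. Both $x'$ and $y$ lie on $R(x)$, and $u(x')\ge u(y')>u(y)$. So $x\succeq x'\succeq y$, and Lemma~\ref{monotone} gives $u(y)\ge u(y')$, a contradiction.

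Thus every element of $\Pi_2(\mu,\nu)$ is induced by a map, and this map solves Monge's problem. The average of two elements is again induced by a map, so the two coincide.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%
\section{Extension to more general structures}\label{extensions}

Analyticity enters in two essential ways. Lemma~\ref{tame} guarantees that a defect which becomes visible at some scale survives in the limit, where it contradicts the minimality of $Q$. For smooth fields it could be lost through oscillations in time. Lemma~\ref{unique} uses analytic continuation to pass from the beginning of a ray to the whole ray. We make no claim for structures which are only smooth.

The argument is qualitative. The constants in \eqref{e:regset} depend on the regular set, as one should expect from the failure of the Measure Contraction Property \cite{borza}. Section~\ref{conclusion} shows that this weak and local substitute, together with uniqueness of rays almost everywhere, is enough for Monge's problem.

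Finally, the operations \eqref{e:ops} use the quadratic form of the action. Whether Theorem~\ref{mainthm} holds in Carnot groups for an arbitrary norm on the horizontal layer, as it does in $\R^n$ by \cite{cdp}, is not decided here.

%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
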